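# The liquid–vapour critical point in the continuum. Finite range interactions in dimension $d\ge4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study point particles in $\mathbb R^d$, $d\ge 4$, with a Kac interaction of fixed finite range $\gamma^{-1}$. The class contains the Lebowitz–Mazel–Presutti model and the continuum Potts gas with two colours. For small $\gamma$ we prove that a line of first order transitions ends at a critical point, where the density jump vanishes and the compressibility diverges. We determine the equation of state on both sides of that point. It has the van der Waals form if $d\ge5$, and acquires logarithmic corrections with exponent $1/3$ if $d=4$. No symmetry between the phases and no correlation inequality is used. The proof applies a restriction to small fields at every length scale, in a way that leaves the partition function unchanged.

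## 1. Introduction

The van der Waals theory predicts a line of first order transitions and a critical point at which the line ends. This paper concerns the second prediction, for configurations $q=(r_1,\dots,r_n)$ of particles with energy

$$H(q)=\int e(\rho_q(r))\,dr,\qquad \rho_q(r)=\sum_i\gamma^dJ(\gamma(r-r_i)).\tag{1.1}$$

The choice $e(u)=-u^2/2+u^4/4!$ is the model of Lebowitz, Mazel and Presutti (LMP) [14], in the form of [17]. The continuum Potts gas of De Masi, Merola, Presutti and Vignaud [5] is the version with several species and a quadratic $e$.

In both models coexistence is proved for small $\gamma$ by the Pirogov–Sinai method. Each pure phase must be a non-degenerate minimum of the mean field free energy, so that correlations decay exponentially in its restricted ensemble. This fails at a critical point. For fixed $\gamma$, therefore, these results do not say how the coexistence line ends. We answer that question at and above the upper critical dimension. Let $\beta$ be the inverse temperature and $\lambda$ the logarithm of the activity.

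**Theorem 1.1.** *Consider the LMP model with $d\ge4$ and $\gamma$ small. There is a point $(\beta_c,\lambda_c)$ near which the density is continuous in $\lambda$ for $\beta\le\beta_c$, and jumps across a continuous curve $\lambda(\beta)$, $\beta>\beta_c$, ending at that point. With $\tau=\beta-\beta_c$, the following asymptotics hold up to positive constant factors.*

| | $d\ge5$ | $d=4$ |
|---|---|---|
| density jump | $\tau^{1/2}$ | $\tau^{1/2}\lvert\log\tau\rvert^{1/3}$ |
| compressibility on the tangent to the curve, $\tau<0$ | $\lvert\tau\rvert^{-1}$ | $\lvert\tau\rvert^{-1}\lvert\log\lvert\tau\rvert\rvert^{1/3}$ |
| $\lvert\rho-\rho_c\rvert$ at $(\beta_c,\lambda_c\pm x)$ | $x^{1/3}$ | $x^{1/3}\lvert\log x\rvert^{1/3}$ |

First order transitions are now known in several other continuum models [7, 10, 15, 18]. These works do not reach a critical point, and the analysis of the Widom–Rowlinson phase diagram in [6] leaves a neighbourhood of it undecided.

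Critical behaviour in high dimension is understood for symmetric lattice models. Correlation inequalities give the Ising magnetization exponents for $d>4$, and give them up to logarithms for $d=4$ [1]. The renormalization group controls the weakly coupled $\varphi^4$ model at and above the critical temperature [2, 8, 9, 16]. The logarithms in Theorem 1.1 were predicted by Larkin and Khmel'nitskii [13]. To our knowledge, a critical point had not been established for a translation invariant continuum fluid with finite range interactions.

We iterate a block spin transformation with a Gaussian kernel, as in Bell and Wilson [3], and expand around constrained minimizers, as in Bałaban's work. The usual obstacle is the presence of large fields. We remove them at each scale by an exact identity (Proposition 4.1), after which every integral has a convex action. At the last scale, coexistence follows from a Peierls argument in which Shearer's entropy inequality [4] replaces the cluster expansion.

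The theorem says nothing about $d=2,3$, where other exponents are expected. For $\beta>\beta_c$ we do not prove that the density is continuous off the curve. We prove only that any further jump is negligible on the scale of the equation of state.

# Part I. Model and main results

## 2. Mean field

Let $J$ be a smooth radial probability density supported in the unit ball, and let $D=\int r_1^2J(r)\,dr$. Let $e$ be real analytic on $[0,\infty)$ with $e(0)=0$. We assume that either $e$ is a polynomial of degree $\ell\ge2$ with positive leading coefficient, or $e$ and each of its derivatives are bounded. In the second case we set $\ell=1$.

The interaction has finite range and $e'$ is bounded below. Hence the pressure

$$p(\beta,\lambda)=\lim\frac1{\mathrm{Vol}}\log\sum_n\frac{e^{\lambda n}}{n!}\int e^{-\beta H(q)}\,dr_1\cdots dr_n$$

exists along growing tori. It is convex in $\lambda$. Its one-sided $\lambda$-derivatives $\rho^-\le\rho^+$ are the densities.

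Put $\Phi(u)=\lambda u-\beta e(u)$. The mean field free energy is $f(u)=u(\log u-1)-\Phi(u)$. We assume that it has an ordinary critical point: at some $(\beta_0,\lambda_0)$ with $\beta_0>0$,

$$f\text{ has a unique minimizer }\rho_0,\qquad f''(\rho_0)=f'''(\rho_0)=0<f''''(\rho_0).\tag{2.1}$$

For the LMP model (2.1) holds with $\rho_0=(2/3)^{1/2}$ and $\beta_0=(3/2)^{3/2}$.

Mixtures with pair potentials give further examples. Let the particles repel ideal species of activities $\beta w_i$ through the potentials $c_i\gamma^dJ(\gamma\,\cdot)$, at unit temperature. Integrating these species out gives (1.1) with $e(u)=\sum_iw_i(1-e^{-c_iu})$. Then (2.1) holds whenever $-ue''(u)$ has a unique, non-degenerate maximum. A single term gives the model of [5] with two colours.

Since $\Phi''(\rho_0)=1/\rho_0$, the function $\Phi$ has a local Legendre transform $\Phi^*$ near $z_0=\log\rho_0$. Set $V(z)=\Phi^*(z)-e^z$ and $\tilde\lambda=\lambda-\lambda_0-e'(\rho_0)(\beta-\beta_0)$. For $z=\Phi'(u)$ we have $V'(z)=u(1-e^{-f'(u)})$. Therefore

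$$V(z_0+y)-V(z_0)=\frac{\rho_0^4f''''(\rho_0)}{24}y^4-\frac{\rho_0(\beta-\beta_0)}{2\beta_0}y^2-\rho_0\tilde\lambda y+\dots\tag{2.2}$$

The omitted terms have weight at least $5$, when $y$, $\beta-\beta_0$, $\tilde\lambda$ are given weights $1,2,3$.

## 3. The critical point

### 3.1 Main result

**Theorem 3.1.** *Let $d\ge4$ and assume (2.1). There are arbitrarily small neighbourhoods $\mathcal U$ of $(\beta_0,\lambda_0)$ such that, for all small $\gamma$, there are $(\beta_c,\lambda_c)\in\mathcal U$ and constants $\rho_c$, $k_c$, $A>0$, $B>0$ with the following properties. Put*

$$\tau=\beta-\beta_c,\qquad \bar h=\lambda-\lambda_c-k_c\tau,$$

*and let $\mathcal L=1$ if $d\ge5$ and $\mathcal L=\lvert\log(|\tau|+|\bar h|^{2/3})\rvert$ if $d=4$. All limits are taken as $(\tau,\bar h)\to0$, with $\gamma$ fixed.*

*(i) At all points of $\mathcal U$ with $\tau\le0$, $\rho^-=\rho^+$.*

*(ii) Every isotherm with $\tau>0$ that meets $\mathcal U$ contains a point $(\beta,\lambda(\beta))\in\mathcal U$ where $\rho^-<\rho^+$. The function $\lambda(\beta)$ is continuous for small $\tau$. Along it, $\bar h=o(\tau^{3/2})$ and*

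$$\rho^\pm=\rho_c\pm(1+o(1))(A\tau/B)^{1/2}\mathcal L^{1/3}.$$

*(iii) For either sign of $\tau$, both values $m=\rho^\pm-\rho_c$ satisfy*

$$\bar h=-A\mathcal L^{-1/3}\tau m+B\mathcal L^{-1}m^3+o(|\tau|^{3/2}+|\bar h|).$$

*(iv) For $\tau\le0$, away from the critical point, $\partial\rho/\partial\lambda$ exists and equals*

$$(1+o(1))\big(A\mathcal L^{-1/3}|\tau|+3B\mathcal L^{-1}m^2\big)^{-1}.$$

### 3.2 Block spin systems

*Blocks and cells.* A torus $\mathbb T$ of odd integer side is tiled by unit cubes, called blocks. Each block may be divided into $\Lambda$ equal cubes, called cells. Spins on blocks are denoted by $s$ and spins on cells by $\sigma$. Both are identified with step functions. The operators $P$ and $P'$ average over blocks and over cells. All constants are independent of $\mathbb T$.

*Norms.* Let $G$ be a smooth function of the spins and of $\theta=(t,h)\in\mathbb R^2$. For a tuple of sites $\mathbf x=(x_1,\dots,x_k)$ and a multi-index $l$ with $|l|\le3$, put $[G]_{\mathbf x,l}=\sup|\partial_{\mathbf x}\partial_\theta^lG|$. The norms *at rate* $\omega$ are

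$$|G|_n=\sum_{k\ge1,\;k+|l|=n}\max_{x_1}\sum_{x_2,\dots,x_k}[G]_{\mathbf x,l}\,e^{\omega\operatorname{diam}\mathbf x}+\sum_{|l|=n}\frac{[G]_{\emptyset,l}}{|\mathbb T|},\qquad\|G\|_n=\sum_{i=1}^n|G|_i.$$

*Walls.* Let $I\subset\operatorname{int}I'$ be compact intervals. A wall is a pair $(\chi,v)$ of smooth functions on $\mathbb R$ such that:

- $\chi$ takes values in $I'$, equals the identity near $I$, and has a compactly supported derivative with $0\le\chi'\le1$;
- $v=Kv_0$, where $v_0\ge0$ is convex, vanishes exactly on $I$, and has $v_0''=1$ wherever $\chi$ is not the identity.

The strength $K$ is always taken large. We write $\nu_N$ for the image of $e^{-Nv(\psi)}d\psi$ under $\chi$. The standard wall has $I=[-\frac14,\frac14]$ and $I'=[-1,1]$.

*The reference action.* Let $U_\theta(\varphi)=g\varphi^4/4+t\varphi^2/2-h\varphi$ and

$$S^*(s,\theta)=\min_\varphi\int_{\mathbb T}\Big(\tfrac12|\nabla\varphi|^2+U_\theta(\varphi)+\tfrac a2(P\varphi-s)^2\Big).\tag{3.1}$$

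**Lemma 3.2.** *For $a$ small and $0<g\le ca$, the minimizer $\varphi(s,\theta)$ extends analytically to $|s_B|\le3$, $|\theta|\le ca$. There $|\varphi|\le4$ and $\|\varphi\|_{C^{1,1/2}}\le C$. The $C^{1,1/2}$ norm of $\partial\varphi/\partial s_B$ on a block $B'$ is at most $Ce^{-\omega_1|B-B'|}$. The constants do not depend on $g$.*

**Proof.** Write $\varphi=\mathcal Rk$ with $\mathcal R=a(a-\Delta)^{-1}$. The Euler–Lagrange equation becomes

$$k=s+(1-P)\varphi-a^{-1}U_\theta'(\varphi).\tag{3.2}$$

We have $\|\mathcal Rk\|_\infty\le\|k\|_\infty$ and $\|\nabla\mathcal Rk\|_\infty\le C\sqrt a\|k\|_\infty$. So (3.2) is an analytic contraction on $\|k\|_\infty\le4$. Its linearization also contracts with weights $e^{\omega_1|r-B|}$, where $\omega_1=c\sqrt a$. The operator $\mathcal R$ maps $L^\infty$ into $C^{1,1/2}$, with or without these weights. For real data the functional is strictly convex by Poincaré's inequality, so the solution is the minimizer. ∎

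By Cauchy's estimate, for $|s|\le2$ every derivative of $\varphi$ decays exponentially in the distance from each differentiated block. Also

$$\partial_BS^*=a(s-P\varphi)_B,\qquad\partial_tS^*=\tfrac12\int\varphi^2,\qquad\partial_hS^*=-\int\varphi.$$

Thus all norms of $S^*$ are bounded at rate $\omega_1/4$. Shrinking lengths by an integer $L$ turns blocks into cells, with $\Lambda=L^d$, and turns $S^*$ into

$$S_L(\sigma,\theta):=L^{4-d}S^*\Big(\frac\sigma L,\frac t{L^2},\frac h{L^3}\Big)=\min_\varphi\int\Big(\tfrac12|\nabla\varphi|^2+U_\theta(\varphi)+\tfrac{aL^2}2(P'\varphi-\sigma)^2\Big).\tag{3.3}$$

*Systems.* Let $\Theta=[-\vartheta,\vartheta]^2$. A system is a pair $(N,E)$, where $N$ is a large number and $E$ is a smooth function on $[-1,1]^{\mathbb T}\times\Theta$. We require that $E$ be invariant under the lattice symmetries, that $E(0,0)=0$, and that $\|E\|_7\le e^{\sqrt N}$. The partition function, with the standard wall, is

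$$Z(\theta)=\int e^{-N(S^*+E)(s,\theta)}\prod_B\nu_N(ds_B).$$

The size of the system is $\varepsilon=\|E\|_5+c_L|E|_6$. The parameters are fixed in the order $a$, $g$, $\omega$, $L$, $K$, $\vartheta$, $c_L$. Here $L$ is large and odd, $K$ is large, and the others are small. In particular all minimizers of $U_\theta$, $\theta\in\Theta$, lie in $[-\frac18,\frac18]$.

### 3.3 The three steps of the proof

In the following statements the side of $\mathbb T$ is a large power of $L$.

**Theorem 3.3 (renormalization).** *Let $(N,E)$ be a system with $\varepsilon$ and $1/N$ small. There are a system $(N',E')$ on a torus $L$ times smaller, numbers $\alpha_i=O(\varepsilon)$, and a function $\mathsf f$ with $C^3$ norm $O(\varepsilon)$, such that for $\theta'\in\Theta$*

$$\log Z(\theta)=\mathrm{const}+N|\mathbb T|\,\mathsf f(\theta')+\log Z'(\theta'),\qquad\varepsilon'\le\varepsilon/2+C/N',$$

*where*

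$$N'=\frac{L^{d-4}N}{1+\alpha_0},\qquad t=(1+\alpha_1)\frac{t'}{L^2}+\alpha_2,\qquad h=(1+\alpha_3)\frac{h'}{L^3}+\alpha_4\frac{t'}{L^2}+\alpha_5.\tag{3.4}$$

*If $d=4$, there is a constant $b_0>0$ such that the numbers produced by the following step satisfy*

$$(\alpha_0',\alpha_1',\alpha_3')=\big(-3,1,\tfrac32\big)\frac{b_0}{N'}+O(\varepsilon^2+\varepsilon N^{-1/2}+N^{-5/4}),\tag{3.5}$$

*up to an error that vanishes as $|\mathbb T|\to\infty$.*

**Theorem 3.4 (from particles to spins).** *Let $\xi^2=6gD/(\rho_0^3f''''(\rho_0))$ and fix $\varepsilon_1>0$. For every large integer $L_0$ and all small $\gamma$, put*

$$t=-\frac{L_0^2(\beta-\beta_0)}{\beta_0D},\qquad h=\frac{L_0^3\tilde\lambda}{D\xi},\qquad N=\gamma^{-d}L_0^{d-4}\rho_0D\xi^2.\tag{3.6}$$

*For $\theta\in\Theta$, the logarithm of the particle partition function on $\gamma^{-1}L_0\mathbb T$ equals $\mathrm{const}+|\mathbb T|\,\mathsf f_0(\theta)+\log Z(\theta)$. Here $Z$ belongs to a system $(N,E)$ of size at most $\varepsilon_1$, and $\mathsf f_0$ is bounded in $C^3$ uniformly in $\mathbb T$.*

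**Theorem 3.5 (the last scale).** *Let $\hat p=\log Z/(N|\mathbb T|)$ and $\delta>0$. If $\varepsilon$ and $1/N$ are small enough, the following hold.*

*(a) $|\hat p(\theta)+\min U_\theta|\le\delta$ on $\Theta$.*

*(b) The derivatives of $\hat p+\min U_\theta$ of orders $1,2,3$ are at most $\delta$ in absolute value on a fixed neighbourhood of $\{\theta\in\Theta/2:\ t\ge0,\ |\theta|_\infty\ge\vartheta/(4L^3)\}$.*

*(c) Let $-\vartheta\le t\le-\vartheta/(5L^3)$ and $\varphi_0=(-t/g)^{1/2}$. There is $h^*$ with $|h^*|\le\delta$ such that, for $|x|\le x_0(\delta)$,*

$$\hat p(t,h^*+x)-\hat p(t,h^*)\ge(\varphi_0-\delta)|x|-\frac{\log4}{N|\mathbb T|}.$$

Theorems 3.3 and 3.4 are proved in Part II. Theorems 3.5 and 3.1 are proved in Part III.

# Part II. The renormalization group

## 4. Restriction to small fields

In this section the spins $\sigma_x\in I'$ live on cells, $\Lambda\le\sqrt N$, and $\nu$ is the product of the measures $\nu_{N/\Lambda}$ of a fixed wall. Actions are invariant under the symmetries of the block lattice.

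### 4.1 An exact identity

The next result shows that a penalty for an unlikely local event can be inserted in every block, at the price of an exponentially small interaction.

**Proposition 4.1.** *Let $D_B\ge0$ be the translates of a smooth function of $(P\sigma)_B$, and put $G_u=G+uN^{-1}\sum_BD_B$ for $0\le u\le1$. Assume that $\|G\|_7$ and the $C^7$ norm of $D_B$ are at most $e^{C\sqrt N}$, and that $|\partial_xG_u|\le C_0/\Lambda$. Assume also that there are $\bar\sigma\in I$, $\kappa>0$, and weights $0\le w_x\le1$ supported in a cube $B_R$ of fixed radius $R$ around $B$, such that*

$$D_B\le e^{-cN}\quad\text{if }|(P\sigma)_B-\bar\sigma|\le2\kappa,$$

$$\sum_xw_x(\sigma_x-\bar\sigma)\partial_xG_u\ge c\quad\text{if }|(P\sigma)_B-\bar\sigma|\ge\kappa.\tag{4.1}$$

*If the wall is strong compared with $C_0$ and $N$ is large, there is a function $\mathcal E$ with the same symmetries such that $\|\mathcal E\|_6\le e^{-c'N}$ and*

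$$\int e^{-NG}d\nu=\int e^{-NG-\sum_BD_B+\mathcal E}d\nu.$$

**Proof.** Let $\mathbb E_{u,B}$ be the expectation for $e^{-NG_u}d\nu$, conditioned on the spins outside $B_R$. We first show that, for every boundary condition,

$$\mathbb E_{u,B}D_B\le e^{-cN}.\tag{4.2}$$

Write $\sigma_x=\chi(\psi_x)$ and apply the flow $\dot\psi_x=-w_x(\psi_x-\bar\sigma)$. A strong wall satisfies

$$(\psi-\bar\sigma)v'(\psi)\ge C_0\,|\chi(\psi)-\bar\sigma-(\psi-\bar\sigma)\chi'(\psi)|.$$

Hence $G_u+\Lambda^{-1}\sum_x v(\psi_x)$ decreases at a rate at least the left side of (4.1). If initially $|(P\sigma)_B-\bar\sigma|\ge2\kappa$, this rate is at least $c$ for a fixed time. The Jacobian of the flow is at least $e^{-C\Lambda}$. By a change of variables, the initial event has probability at most $e^{-cN+C\Lambda}$. This gives (4.2).

Now solve the linear equation

$$\partial_uY=\sum_B\mathbb E_{u,B}[D_BY],\qquad Y|_{u=0}=1.$$

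Then $Y\ge1$, and $\int Ye^{-NG_u}d\nu$ does not depend on $u$. It remains to bound $\mathcal E=\log Y$, which satisfies

$$\partial_u\mathcal E(\sigma)=\sum_B\int D_B(\tilde\sigma)\,e^{g_B(\tilde\sigma)+\mathcal E(\tilde\sigma)-\mathcal E(\sigma)}\,\nu(d\tilde\sigma_{B_R}).\tag{4.3}$$

Here $\tilde\sigma=\sigma$ outside $B_R$, and $e^{g_B}$ is the conditional density.

Apply a derivative $\partial=\partial_{\mathbf x}\partial_\theta^l$ of order at most $6$, with $\mathbf x\ne\emptyset$. Consider first the term in which $\partial$ acts as a whole on $\mathcal E(\tilde\sigma)-\mathcal E(\sigma)$. It is a positive weight times $\partial\mathcal E(\tilde\sigma)-\partial\mathcal E(\sigma)$, or times $-\partial\mathcal E(\sigma)$ if $\mathbf x$ meets $B_R$. Evaluating at a point where $|\partial\mathcal E|$ is maximal shows that this term cannot increase $[\mathcal E]_{\mathbf x,l}$.

Every other term contains a product of two kinds of factors. Measure a factor by summing its supremum over its sites $\mathbf y$, with the exponential weight of $\operatorname{diam}(\mathbf y\cup B)$. This measure is submultiplicative.

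- Derivatives of $\mathcal E(\tilde\sigma)-\mathcal E(\sigma)$ of order at most $5$ have measure at most $C\Lambda\|\mathcal E\|_6$. If no site lies in $B_R$, use one more derivative, inside $B_R$.
- Derivatives of $g_B$ of order at most $6$ have measure at most $e^{C\sqrt N}$. Indeed $g_B(\tilde\sigma)=-\log\int e^{N[G_u(\tilde\sigma)-G_u(\hat\sigma)]}\nu(d\hat\sigma_{B_R})$, and the same argument applies with $\|G_u\|_7$.

By translation invariance, summing over $B$ with $x_1$ fixed is bounded by summing over $x_1$ with $B$ fixed. Pure $\theta$-derivatives contain only the two kinds of factors just described. So, as long as $\|\mathcal E\|_6\le1/N$, (4.2) shows that $\|\mathcal E\|_6$ grows at rate at most $e^{-cN+C\sqrt N}$. Integrate up to $u=1$. ∎

### 4.2 The weights

Centre $B$ at the origin. For $1\ll\varrho\ll R_1$ put

$$w(r)=(1+|r|^2/\varrho^2)^{1-d/2}\exp\Big(1-\sqrt{1+|r|^2/R_1^2}\Big).$$

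The first factor is superharmonic. Direct differentiation gives

$$|\nabla w|\le\frac{Cw}\varrho,\qquad|\nabla^3w|\le Cw,\qquad\Delta w\le\frac{Cw}{R_1^2},\qquad\int w\le C\varrho^{d-2}R_1^2.$$

Completing the square, for every bounded function $\phi$,

$$\int\Big(\frac g8w\phi^4-C(\Delta w)_+\phi^2\Big)\ge-C\varrho^{d-2}R_1^{-2}.\tag{4.4}$$

Let $w_x$ be the cell averages of $w$, and extend configurations periodically. Truncating $w$ outside a large cube $B_R$ changes the left side of (4.1) arbitrarily little. We therefore verify (4.1) without truncation.

**Lemma 4.2.** *Let $L\ge1$ and $\kappa>0$. Let $\theta_0$ have $t_0\ge0$, and let $\bar\sigma$ minimize $U_{\theta_0}$. For large $\varrho$, then large $R_1$, and $\theta$ close to $\theta_0$, inequality (4.1) holds with $S_L$ in place of $G_u$.*

**Proof.** Let $\varphi$ be the minimizer in (3.3) and put $\phi=\varphi-\bar\sigma$. The step function $j=aL^2(\sigma-P'\varphi)$ satisfies $j_x=\Lambda\partial_xS_L$ and $j=-\Delta\varphi+U'_\theta(\varphi)$. The sum in (4.1) therefore equals

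$$\int\Big(\frac{wj^2}{aL^2}+w|\nabla\phi|^2-\tfrac12\phi^2\Delta w+w\phi U_\theta'(\varphi)\Big)-\int(w-P'w)\,j\,(\phi-P'\phi).$$

For large $\varrho$, the last integral is absorbed by half of the first two terms. Also $\phi U_{\theta_0}'(\varphi)\ge g\phi^4/4$. By (4.4), the sum is at least $c\int_B(j^2+\phi^4)$ minus an arbitrarily small error. This integral is bounded below, because $P\sigma-\bar\sigma=P\phi+Pj/(aL^2)$. ∎

### 4.3 Bounded block spins

For $b>0$ and the standard wall, let

$$\mathsf m(y)=\int e^{-Nb(y-s)^2/2}\nu_N(ds),\qquad D(y)=\log\frac{\sup\mathsf m}{\mathsf m(y)},\qquad D_B=D((P\sigma)_B).$$

For $|y|\le\frac18$, both $D$ and $D'$ are $O(e^{-cN})$. For every $y$ we have $D'(y)/N=b(y-\langle s\rangle)$. For $y>0$, all minimizers of $b(y-\chi(\psi))^2/2+v(\psi)$ satisfy $\chi(\psi)\le y$, and the reverse inequality holds for $y<0$. Thus $\operatorname{sign}(y)D'(y)/N\ge-o(1)$ as $N\to\infty$, uniformly on bounded sets.

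If $\varrho$ is large, $P(w\sigma)$ has the sign of $P\sigma$ in every block where $|P\sigma|\ge\frac18$. So the penalties contribute at least $-o(1)$ to (4.1) when $\bar\sigma=0$.

Suppose that $G$ satisfies the size bounds of Proposition 4.1, and satisfies (4.1) by itself with $\bar\sigma=0$ and $\kappa=\frac1{16}$. We obtain

$$\int e^{-NG}d\nu=\mathrm{const}\int\exp\Big(-NF\Big[G+\tfrac b2\|P\sigma-s\|^2-\frac{\mathcal E}N\Big]\Big)\prod_B\nu_N(ds_B),\tag{4.5}$$

where $\|\cdot\|$ is the $L^2$ norm and

$$F[G](s,\theta)=-N^{-1}\log\int e^{-NG(\sigma,s,\theta)}\nu(d\sigma).$$

### 4.4 Convex integrals

Write $y=(s,\theta)$, where $s$ may be absent. Measure functions of $\sigma$ at a rate $\omega'$. We call $G(\sigma,y)$ *admissible* if $|\partial_xG|\le C_0/\Lambda$, the wall is strong compared with $C_0$, and

$$\sum_{x,x'}f_xf_{x'}\partial_x\partial_{x'}G\ge\frac{c_1}\Lambda\sum_xf_x^2,\qquad\sum_{x'}[G]_{(x,x'),0}\,|x-x'|^2e^{\omega'|x-x'|}\le\frac{C_1}\Lambda.\tag{4.6}$$

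Let $\mathsf A\ge\Lambda+1$ bound the norms that appear in the hypotheses below.

**Proposition 4.3.** *The following bounds hold at every rate $\omega\le\omega_0(c_1,C_1,\omega')$.*

*(i) Let $G$ be admissible with $\|G\|_6\le\mathsf A$, and let it depend on $s$ only through $\frac b2\|P\sigma-s\|^2$. Then $\|F[G]\|_7\le(\mathsf AN)^C$.*

*(ii) Let $G$ be admissible, with norms at most $\mathsf A$ up to a sufficiently high fixed order, any number of $\theta$-derivatives being allowed. Let its minimizer $\sigma^0(y)$ take values in $\operatorname{int}I$. Put $\Omega=\frac12\log\det\partial_\sigma^2G(\sigma^0,y)$. Then $\|\Omega\|_6\le\mathsf A^C$ and*

$$\|F[G]-G(\sigma^0,y)-\Omega/N\|_6\le\mathsf A^CN^{-5/4}.$$

*(iii) In addition let $G+E$ be admissible, with $\bar\varepsilon=\|E\|_6\le1$. Put $F_E=F[G+E]-F[G]$. Then*

$$\|F_E-E(\sigma^0,y)\|_5\le\mathsf A^C\bar\varepsilon(\bar\varepsilon+N^{-1/2}).$$

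*The sixth derivative of $F_E$ is an average of the sixth derivative of $E$, contracted in each index with the first derivative of $y\mapsto(\sigma^0,y)$, plus a kernel of norm at most $\mathsf A^C(\|E\|_5+\bar\varepsilon N^{-1/2})$.*

The proof is in the Appendix. In Sections 5 and 6 we have $\omega'=1$, and $c_1,C_1$ do not depend on $L$ or $L_0$. We fix $\omega\le\min(\omega_0,\omega_1/20)$ accordingly.

## 5. One renormalization step

We prove Theorem 3.3. In Sections 5.1–5.3, $C$ is independent of $L$ and $\vartheta$, while $C_L$ may depend on both.

### 5.1 Normalization

Give $s,t,h$ the weights $1,2,3$. The *jet* of an invariant function $E$ consists of eight numbers:

- the Taylor coefficients of $m,m^2,m^3,m^4,tm,tm^2,hm$ in $E(s\equiv m,\theta)/|\mathbb T|$;
- the second moment $\sum_x|x|^2\partial_0\partial_xE(0,0)$.

With $\varphi=\varphi(s,\theta)$, the jets of

$$\int\varphi,\quad\int\varphi^2,\quad\int\varphi^3,\quad\int\varphi^4,\quad t\!\int\varphi,\quad t\!\int\varphi^2,\quad h\!\int\varphi,\quad\int|\nabla\varphi|^2\tag{5.1}$$

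form a basis. Indeed, for constant $s$ the difference $\varphi-s$ has weight at least $3$, and the last function vanishes on constants but has nonzero second moment.

The jet of $\|P\varphi-s\|^2$ is zero. On constants this function has weight $6$, and its Hessian is a multiple of the square of a symmetric kernel with zero sum. Here and in Section 5.4, identities for second moments hold up to errors that vanish as $|\mathbb T|\to\infty$.

Make the substitution

$$N=(1+\alpha_0)\tilde N,\quad t=(1+\alpha_1)\tilde t+\alpha_2,\quad h=(1+\alpha_3)\tilde h+\alpha_4\tilde t+\alpha_5,\quad s=(1+\alpha_6)\tilde s+\alpha_7.$$

At $\alpha=0$, the derivatives of $(1+\alpha_0)S^*$ in $\alpha_0,\dots,\alpha_7$ have the jets of the integrals of

$$\tfrac12|\nabla\varphi|^2+U_\theta,\quad\tfrac t2\varphi^2,\quad\tfrac12\varphi^2,\quad-h\varphi,\quad-t\varphi,\quad-\varphi,\quad|\nabla\varphi|^2+\varphi U_\theta',\quad U'_\theta.\tag{5.2}$$

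These span the same space of jets as (5.1). By the inverse function theorem there is $\alpha$ with $|\alpha|\le C\|E\|_5$ such that

$$(1+\alpha_0)(S^*+E)(s,\theta)=(S^*+\tilde E)(\tilde s,\tilde\theta)+|\mathbb T|\,\tilde{\mathsf f}(\tilde\theta),$$

where $\tilde E$ has zero jet and $\tilde E(0,\tilde\theta)=0$. For $\tilde\theta\in\Theta/2$ we have

$$\|\tilde E\|_5+\|\tilde{\mathsf f}\|_{C^3}\le C\|E\|_5,\qquad\|\tilde E\|_6\le C\|E\|_6.$$

### 5.2 Integration

Shrink lengths by $L$ and put $\sigma=L\tilde s$, $t'=L^2\tilde t$, $h'=L^3\tilde h$ and $N'=L^{d-4}\tilde N$. The action becomes $N'(S_L+E_L)$, where

$$E_L(\sigma,\theta')=L^{4-d}\tilde E(\sigma/L,t'/L^2,h'/L^3).$$

By Lemma 4.2 with $\theta_0=0$, this action satisfies (4.1) if $\vartheta$ and $\varepsilon$ are small. Apply (4.5) with $1/b+1/(aL^2)=1/a$, and write the resulting $F$ as $S^*+E'+\mathrm{const}$.

With this $b$, the minimum over $\sigma$ of $G=S_L+\frac b2\|P\sigma-s\|^2$ is exactly $S^*(s,\theta')$. It is attained at

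$$\sigma^0=P'\varphi+L^{-2}(s-P\varphi),\qquad\varphi=\varphi(s,\theta').\tag{5.3}$$

Since $|\sigma^0|\le5$, this lies inside the rescaled interval $I$, which is close to $[-L/4,L/4]$. The Hessian of $G$ is the quadratic form

$$f\mapsto\min_u\int\big(|\nabla u|^2+U''u^2+aL^2(P'u-f)^2+b(Pf)^2\big),\tag{5.4}$$

where $U''\ge-\vartheta$ is evaluated at the minimizer in (3.3). Poincaré's inequality on blocks gives the first bound in (4.6), uniformly in $L$. The second follows from Lemma 3.2 by scaling. So Proposition 4.3 applies, and its part (i) gives $\|E'\|_7\le e^{\sqrt{N'}}$.

### 5.3 Contraction

**Lemma 5.1.** $\|E_L(\sigma^0,\theta')\|_5\le CL^{-1/2}\|\tilde E\|_5$.

**Proof.** By the chain rule, each derivative is a sum of terms

$$L^{4-d-r-n}\,\partial_\theta^l\partial_s^r\tilde E(\sigma^0/L,\tilde\theta)(f_1,\dots,f_r).$$

Here $n$ is the weight of $\partial_\theta^l$ and the $f_i$ are derivatives of $\sigma^0$. The factor $L^{-d}$ turns the sum over the first cell into an integral. The exponential decay of the $f_i$ controls the sums and weights in the new norm.

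Expand $\partial_\theta^l\partial_s^r\tilde E$ at $(0,0)$ up to total weight $4$. The remainders, and all terms with $r+n\ge5$, contribute at most $CL^{-1}\|\tilde E\|_5$. We are left with terms

$$L^{4-r-n}L^{-d}\sum k(x_1,\dots,x_r)f_1(x_1)\cdots f_r(x_r),\qquad r\ge1,\quad r+n\le4,$$

where $f_i$ may now also be $\sigma^0$. Each kernel $k$ is invariant under the lattice symmetries and decays like $e^{-\omega L\operatorname{diam}}$. Its sum is zero because the jet vanishes. In particular $k=0$ if $r=1$.

By (5.3) and Lemma 3.2,

$$f_i(x')=f_i(x)+f_i'(x)\cdot(x'-x)+O(|x'-x|^{3/2}),$$

with the same exponential decay in all coefficients. The term $L^{-2}(s-P\varphi)$ is included in the remainder, since distinct cells are at distance at least $1/L$.

Expand around $x_1$. The constant term vanishes because $k$ has zero sum, and the linear term vanishes by reflection. We gain $L^{-3/2}$, which suffices if $r+n\ge3$.

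If $r=2$ and $n=0$, write the sum as

$$-\tfrac12\sum k(x,x')\big(f_1(x)-f_1(x')\big)\big(f_2(x)-f_2(x')\big).$$

The matrix of second moments of $k$ vanishes, by cubic symmetry and the last jet condition. We gain $L^{-5/2}$ against the prefactor $L^2$. ∎

The leading sixth order term in Proposition 4.3(iii) has six indices, each contributing a factor at most $C/L$. Its norm is thus at most $CL^{-2}|\tilde E|_6$. With $\bar\varepsilon=\|E\|_6$, we obtain

$$\|E'\|_5\le CL^{-1/2}\|E\|_5+C_L\big(\bar\varepsilon^2+\bar\varepsilon N'^{-1/2}+1/N'\big),$$

$$|E'|_6\le CL^{-2}|E|_6+C_L\big(\|E\|_5+\bar\varepsilon N'^{-1/2}+1/N'\big).$$

Choose $L$ large, then $c_L$ small, then $\varepsilon$ and $1/N$ small. This gives $\varepsilon'\le\varepsilon/2+C_L/N'$.

### 5.4 Four dimensions

By Proposition 4.3, the jet of $E'$ equals that of $E_L(\sigma^0,\theta')+\Omega/N'$, up to the error in (3.5).

Let $M$ be the derivative of $s\mapsto\varphi$ at $(0,0)$, on the infinite lattice. A polynomial $\varphi$ of degree at most $2$ solves the linearized equation with $s_B=\varphi(B)+(\frac1{24}-\frac1a)\Delta\varphi$. Hence $M$ acts on such polynomials as $1+c\Delta$ for a constant $c$.

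It follows that $E_L(\sigma^0,\theta')$ has zero jet. On constants it has weight at least $5$. Its second moment vanishes because the linearization of (5.3) preserves polynomials of degree at most $2$, and the Hessian of $\tilde E$ at $(0,0)$ annihilates them.

To compute the jet of $\Omega$, put $\mathsf v=U_{\theta'}''(\varphi)$ and

$$\mathcal C=(-\Delta+\mathsf v+aP)^{-1},\qquad\mathcal C_L=(-\Delta+\mathsf v+aL^2P')^{-1}.$$

Then $0\le\mathcal C_L\le\mathcal C$. Differentiating (5.4) and using the Schur complement formula gives

$$d\Omega=\tfrac12\operatorname{tr}[(\mathcal C-\mathcal C_L)\,d\mathsf v].$$

For constant $s$, therefore, $\Omega/|\mathbb T|=\mathrm{const}+\mathsf c_1\mathsf v-\mathsf c_2\mathsf v^2+O(\mathsf v^3)$. With the operators evaluated at $\mathsf v=0$,

$$\mathsf c_2=\frac{\operatorname{tr}[(\mathcal C-\mathcal C_L)(\mathcal C+\mathcal C_L)]}{4|\mathbb T|}\ge\frac{\operatorname{tr}(\mathcal C-\mathcal C_L)^2}{4|\mathbb T|}.$$

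The kernels decay exponentially and $\mathcal C\neq\mathcal C_L$. So $\mathsf c_2$ has a positive limit as $|\mathbb T|\to\infty$.

The quadratic part of $\Omega$ at $\theta'=0$ is $\frac{3g}2\int(\mathcal C-\mathcal C_L)(r,r)(Ms)^2\,dr$, with a periodic coefficient. Let $M_0$ be the response to a unit spin at the origin. For a polynomial $Q$ of degree at most $2$, the formula for $M$ gives

$$\sum_BM_0(r-B)Q(r-B)=Q(0)+c\Delta Q,$$

which does not depend on $r$. Hence the periodic coefficient may be replaced by its mean when computing the second moment. Thus $\Omega$ has the jet of $\int(\mathsf c_1\mathsf v-\mathsf c_2\mathsf v^2)$, where $\mathsf v=t'+3g\varphi^2$.

Put $b_0=12g\lim\mathsf c_2$ and $x=b_0/N'$. Apart from a shift of $t'$, the term $\Omega/N'$ multiplies $t'$ by $1-x$ and $g$ by $1-3x$. By (5.2), the next normalization solves, to first order,

$$\alpha_0'+2\alpha_6'=0,\quad\alpha_0'+4\alpha_6'=3x,\quad\alpha_0'+2\alpha_6'+\alpha_1'=x,\quad\alpha_0'+\alpha_6'+\alpha_3'=0.$$

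This gives (3.5), and Theorem 3.3 is proved. ∎

## 6. The effective Hamiltonian of the particles

We prove Theorem 3.4.

### 6.1 The dual field

Measure lengths in units of $\gamma^{-1}$ and put $\Gamma=\gamma^{-d}$. Divide the unit cubes $Q$ into cells of side $\eta\asymp\Gamma^{-\alpha}$, where $\alpha>0$ is small, and put $\mathsf M=\Gamma\eta^d$. For a function $z$ on the cell centres define

$$\mathcal Jz(r)=\frac{\sum_xJ(r-x)z_x}{\sum_xJ(r-x)}.$$

By Poisson summation, $\eta^d\sum_xJ(r-x)=1+O(\eta^k)$ for every $k$. Both $\mathcal J$ and its adjoint $\mathcal J^*$ preserve constants. Put $u_x=\mathcal J^*(\Gamma^{-1}\sum_i\delta_{r_i})(x)$, so that $\mathsf M\sum_xz_xu_x=\sum_i\mathcal Jz(r_i)$.

Write $z=z_0+\xi\sigma/L_0$. Use a wall with $I=[-5,5]$ and with $I'$ slightly larger. After lengths are shrunk by $L_0$, there are $\Lambda=(L_0/\eta)^d$ cells per block.

**Proposition 6.1.** *The particle partition function equals $\mathrm{const}\int e^{-N(G^0+E^0)}d\nu$, where, in the shrunk units,*

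$$G^0=\frac{L_0^4}{\rho_0D\xi^2}\int\big(\Phi^*(z)-e^{\mathcal Jz}\big),$$

*and $\|E^0\|_7\le\Lambda^C/N$ at rate $1$.*

**Proof.** *A single cell.* Let $z_\pm$ correspond to $\sigma=\pm5$, and let $u_\pm=(\Phi^*)'(z_\pm)$. By (2.2), $\pm(u_\pm-e^{z_\pm})=\pm V'(z_\pm)>0$, uniformly on $\Theta$. Take $I'$ close to $I$. Then there is a compact interval $\mathcal K\subset(u_-,u_+)$ whose interior contains every value $\bar u=e^z$ with $\sigma\in I'$.

By Laplace's expansion we can choose recursively a positive amplitude $\mathsf b=\sqrt{\mathsf M}\sum_{i\le n}\mathsf b_i(z,\theta)\mathsf M^{-i}$ such that

$$\mathsf R(u):=e^{\mathsf M\Phi(u)}\Big/\int e^{\mathsf M(zu-\Phi^*(z))}\,\mathsf b\,\nu_{N/\Lambda}(d\sigma)=1+O(\Gamma^{-k})\quad\text{on }\mathcal K.$$

Here $k$ is as large as we wish, and the estimate holds with three $\theta$-derivatives. For all $u\ge0$,

$$\mathsf R(u)\le C\mathsf M(1+u)e^{\mathsf M\,\mathsf r(u)},\qquad\mathsf r(u)=\Phi(u)-\max_{z_-\le z\le z_+}(zu-\Phi^*(z)).$$

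Let $\mathcal I(u|\bar u)=u\log(u/\bar u)-u+\bar u$. The function $\mathsf r$ vanishes on $[u_-,u_+]$. For $u\ge u_+$,

$$\mathcal I(u|e^{z_+})-\mathsf r(u)=f(u)-V(z_+)\ge f(u_+)-V(z_+)=\mathcal I(u_+|e^{z_+})>0.$$

The middle inequality follows from (2.2) near $\rho_0$, and from (2.1) elsewhere. The same argument applies for $u\le u_-$. Using also the growth of $e$, we can choose $I'$ and $\kappa>0$ such that, for $u\notin\mathcal K$ and all $\bar u$ as above,

$$(1+\kappa)\bar{\mathsf r}(u)\le\mathcal I(u|\bar u)-\kappa(1+u),\qquad\bar{\mathsf r}(u):=\big(\mathsf r(u)+\kappa(1+u^\ell)\big)_+.\tag{6.1}$$

Set $\bar{\mathsf r}=0$ on $\mathcal K$.

*Discretization.* With a smooth symmetric partition of unity, write

$$\Gamma\int\Phi(\rho_q)=\mathsf M\sum_x\Phi(u_x)+\sum_Q\mathsf e_Q.$$

Let $\Gamma n_Q$ be the number of particles near $Q$, where "near" means within a fixed distance. Poisson summation gives $|\mathsf e_Q|\le C_i\Gamma\eta^i(1+n_Q)^{i+\ell}$ for every $i$. This is $O(\Gamma^{-k})$ if $n_Q\le\eta^{-1/2}$. Otherwise, the first order bound and Jensen's inequality give

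$$|\mathsf e_Q|\le C\Gamma\eta\,n_Q^\ell\le C\sum_{Q'\text{ near }Q}m_{Q'},\qquad m_Q=\eta\mathsf M\sum_{x\in Q}u_x^\ell\mathbf 1_{u_x\notin\mathcal K}.$$

Adding $C\sum_{Q'\text{ near }Q}(m_Q-m_{Q'})$ to each $\mathsf e_Q$ does not change the total. So we may assume $\mathsf e_Q\le\Gamma^{-k}+Cm_Q$.

Put $F_Q=e^{\mathsf e_Q}\prod_{x\in Q}\mathsf R(u_x)$. The partition function is exactly

$$\int e^{-NG^0}\;\mathbb E_z\Big[\prod_QF_Q\Big]\prod_x\mathsf b(z_x,\theta)\,d\nu,\tag{6.2}$$

where $\mathbb E_z$ is the Poisson expectation with intensity $\Gamma e^{\mathcal Jz}$.

*Expansion.* The function $F_Q-1$ and its $\theta$-derivatives are bounded by $Y_Q\prod_{x\in Q}e^{\mathsf M\bar{\mathsf r}(u_x)}$, where

$$Y_Q=\Gamma^C(1+n_Q)^C\big(\Gamma^{-k}+\mathbf 1\{u_x\notin\mathcal K\text{ for some }x\text{ near }Q\}\big).$$

Put $\bar u=\mathcal J^*e^{\mathcal Jz}$. For real $y_x$, Jensen's inequality gives

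$$\mathbb E_ze^{\mathsf M\sum_x y_xu_x}=\exp\Big(\Gamma\int e^{\mathcal Jz}(e^{\mathcal Jy}-1)\Big)\le\prod_xe^{\mathsf M\bar u_x(e^{y_x}-1)}.$$

Cut the complement of $\mathcal K$ into short intervals and apply the exponential Chebyshev inequality. By (6.1), for every set $X$ of cells,

$$\mathbb E_z\prod_{x\in X}e^{(1+\kappa)\mathsf M\bar{\mathsf r}(u_x)}\mathbf 1_{u_x\notin\mathcal K}\le e^{-c\mathsf M|X|}.$$

Hence the product of $e^{\mathsf M\bar{\mathsf r}(u_x)}$ over the cells of $n$ unit cubes has $L^{1+\kappa}$ norm at most $2^n$. The $Y_Q$ have a finite range of dependence, and each of their $L^q$ norms, $q<\infty$, is $O(\Gamma^{C-k})$. By Hölder's inequality, for distinct cubes,

$$\Big|\mathbb E_z\prod_{i=1}^n(F_{Q_i}-1)\Big|\le\Gamma^{(C-k)n}.\tag{6.3}$$

The same holds for derivatives up to order seven, since a $z$-derivative only inserts a factor bounded by $C\Gamma(1+n_Q)$.

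These expectations depend only on nearby values of $z$, and factorize over distant groups of cubes. So $\mathbb E_z\prod_QF_Q$ is the partition function of a polymer gas. By the Kotecký–Preiss theorem [12], if polymer weights are at most $\epsilon^{\rm size}$ with $\epsilon$ small, the logarithm is an absolutely convergent sum over clusters. Moreover the clusters through a given cube remain summable after multiplication by $\epsilon^{-{\rm size}/2}$. For large $k$, (6.3) and termwise differentiation give $\|\log\mathbb E_z\prod_Q F_Q\|_7\le1$. Finally, $\log\mathsf b$ has bounded derivatives. The claim follows from (6.2). ∎

### 6.2 The first block spin transformation

Put $\mathsf K=\mathcal J^*\mathcal J$ and $\Xi(\sigma)=(L_0/\xi)(e^{\xi\sigma/L_0}-1)$. Then

$$\Lambda\partial G^0=U^{0\prime}(\sigma)+\frac{L_0^2}D\big(\Xi(\sigma)-\mathcal J^*\Xi(\mathcal J\sigma)\big),\tag{6.4}$$

where $U^0=L_0^4V(z)/(\rho_0D\xi^2)$. By (2.2) and (3.6), $U^{0\prime}=U_\theta'+O(1/L_0)$, uniformly on bounded complex sets.

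The operator $\mathsf K$ has range $O(1/L_0)$. It differs from convolution with the rescaled $J*J$ by $O(\eta)$, in the operator norms of $L^1$ and $L^\infty$. This difference is negligible, because $\gamma\to0$ after $L_0$ is fixed. We verify three properties of $G^0$.

*Inequality (4.1).* The function $\Psi(\sigma)=\int_0^\sigma y\,\Xi'(y)dy$ is convex on $I'$, with $0\le\Psi\le\sigma^2$. Since $\Xi$ is increasing, $\sigma(\Xi(\sigma)-\Xi(y))\ge\Psi(\sigma)-\Psi(y)$. Jensen's inequality then gives

$$\sigma\big(\Xi(\sigma)-\mathcal J^*\Xi(\mathcal J\sigma)\big)\ge(1-\mathsf K)\Psi(\sigma).$$

Also $L_0^2(1-\mathsf K)w/D=-\Delta w+O(w/L_0)$. Thus the sum in (4.1), with $\bar\sigma=0$, is at least

$$\int\big(gw\sigma^4-(\Delta w)_+\sigma^2\big)-C(\vartheta+1/L_0)\int w.$$

By (4.4), inequality (4.1) holds, with $\vartheta$ independent of $L_0$.

*Convexity.* The Hessian form of $G^0$ is

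$$\int U^{0\prime\prime}f^2+\frac{L_0^2}D\int\big(\mathcal J(\Xi'(\sigma)f^2)-\Xi'(\mathcal J\sigma)(\mathcal Jf)^2\big).$$

In each average $\mathcal J$, write $f$ as its mean plus a fluctuation. Use $\Xi'=1+O(\xi/L_0)$ and $\mathcal J\Xi'(\sigma)\ge\Xi'(\mathcal J\sigma)$. The form is then at least

$$\frac{L_0^2}{2D}\big(f,(1-\mathsf K)f\big)-C(g+\vartheta+1/L_0)\|f\|^2.$$

Since $1-\hat J(k)^2\ge c\min(|k|^2,1)$, splitting into low and high frequencies gives

$$\|f-Pf\|^2\le CL_0^2\big(f,(1-\mathsf K)f\big)+o(1)\|f\|^2.$$

For $g,\vartheta\ll a$, the action $G^0+\frac a2\|P\sigma-s\|^2$ therefore satisfies (4.6), uniformly in $L_0$.

*The minimizer.* Let

$$\mathcal R_0=a\big(a+L_0^2(1-\mathsf K)/D\big)^{-1}=p_0\sum_{n\ge0}(1-p_0)^n\mathsf K^n,\qquad p_0=\frac{aD}{aD+L_0^2}.$$

By the central limit theorem in total variation, $\mathcal R_0\to\mathcal R$ in $L^\infty$ operator norm, as $\eta\to0$ and then $L_0\to\infty$.

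We have $|\nabla J|^2\le CJ$, so the $n$-th convolution power of the rescaled $J*J$ has Fisher information at most $CL_0^2/n$. By Cauchy–Schwarz, its gradient has $L^1$ norm at most $CL_0n^{-1/2}$. The weight $e^{\omega_1|r|}$ costs a further factor $Ce^{C\omega_1^2n/L_0^2}$. Summing over $n$ gives

$$|\mathcal R_0k(r)-\mathcal R_0k(r')|\le C\sqrt a\,(|r-r'|+1/L_0)\|k\|_\infty,\tag{6.5}$$

together with its weighted version for $\omega_1=c\sqrt a$.

Put $\Xi(\sigma)=\mathcal R_0k$. By (6.4), the equation for the minimizer $\sigma^0$ is

$$k=s+\Xi(\sigma)-P\sigma-a^{-1}U^{0\prime}(\sigma)-\frac{L_0^2}{aD}\mathcal J^*\big[\mathcal J\Xi(\sigma)-\Xi(\mathcal J\sigma)\big].$$

The bracket is bounded by $\sup|\Xi''|$ times the squared oscillation of $\sigma$ over distances $O(1/L_0)$. By (6.5), the last term and its derivative in $k$ are $O(1/L_0)$. So this is an analytic contraction, and it converges uniformly to (3.2).

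Consequently $\sigma^0\to\varphi$ uniformly on the complex domain of Lemma 3.2, and the derivatives of $\sigma^0$ decay uniformly. In particular $|\sigma^0|<5$. The $s$-gradient of the minimum value is $a(s-P\sigma^0)$. By Cauchy's estimate, all derivatives of the minimum value that contain a spin index converge to those of $S^*$, in our norms.

Now apply (4.5) with $b=a$, and Proposition 4.3 with $\mathsf A=\Lambda^C$. For small $\alpha$ all error terms vanish as $\gamma\to0$. Put the value of $F-S^*$ at $s=0$ into $\mathsf f_0$, and call the rest $E$. Its pure $\theta$-derivatives are then controlled by those with a spin index. Theorem 3.4 is proved. ∎

# Part III. The phase diagram

## 7. The last scale

We prove Theorem 3.5. We have $S^*\ge|\mathbb T|\min U_\theta$, with equality at a constant configuration. Integrating over a box of side $1/N$ around that configuration proves (a).

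### 7.1 One phase

By compactness it suffices to prove (b) near a given $\theta_0\ne0$ with $t_0\ge0$. Let $\bar\sigma$ minimize $U_{\theta_0}$, and put $\mathsf v_0=U''_{\theta_0}(\bar\sigma)>0$. Choose a smooth convex function $v_1$ that vanishes on $[-2\kappa,2\kappa]$ and has $v_1''=1$ outside $[-3\kappa,3\kappa]$.

By Lemma 4.2 with $L=1$, Proposition 4.1 applies with $D_B=Nv_1(s_B-\bar\sigma)$. We claim that $G=S^*+\sum_Bv_1(s_B-\bar\sigma)$ is admissible for small $\kappa$.

Let $X$ be the set of blocks with $|s_B-\bar\sigma|>3\kappa$. The Hessian form of $G$ is at least

$$\min_u\int\big(|\nabla u|^2+U_\theta''(\varphi)u^2+a(Pu-f)^2\big)+\sum_{B\in X}f_B^2.$$

By Lemma 3.2, $U''_\theta(\varphi(r))\ge\mathsf v_0/2-Cg\sum_{B\in X}e^{-\omega_1|r-B|}$. Poincaré's inequality along chains of blocks gives

$$\sum_{B\in X}\int e^{-\omega_1|r-B|}u^2\le C\sum_{B\in X}(Pu)_B^2+C\int|\nabla u|^2.$$

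These constants do not depend on $g$, so the negative term is absorbed when $g$ is small. This proves the claim.

For $\theta$ near $\theta_0$, the minimum of $G$ is $|\mathbb T|\min U_\theta$. Proposition 4.3 with $y=\theta$ now gives (b). ∎

### 7.2 Two phases

Fix $t$ as in (c). We choose $\delta_1$ small, then $R$ large. Below, $\epsilon$ denotes quantities that can afterwards be made arbitrarily small by taking $|h|$, $\varepsilon$ and $1/N$ small. Blocks are denoted by $x$.

*Local energies.* Normalize $\nu_N$ to be a probability. Up to a constant, the action is $S=\sum_x(e_x+r_x)$. Here $e_x\ge0$ is the integral over $x$ of the integrand in (3.1), at $h=0$ and at the minimizer $\varphi$, minus $\min U_{(t,0)}$. The remainder is

$$r_x=s_x\int_0^1\partial_x\hat E(us)\,du,\qquad\hat E=E+S^*(\cdot,t,h)-S^*(\cdot,t,0).$$

Thus $|r_x|\le\epsilon$. Changing the spins at distance more than $n$ from $x$ changes $r_x$ by at most $\epsilon e^{-\omega n}$.

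Let $\operatorname{Ent}\le0$ denote entropy relative to the product measure. For a random configuration $\sigma$ put $\mathcal F(\sigma)=\operatorname{Ent}(\sigma)-N\,\mathbb ES(\sigma)$. Then $\mathcal F(\sigma)\le\log Z$, with equality for the Gibbs configuration $s$. As in (a), $\log Z\ge-\epsilon N|\mathbb T|$. Hence $\mathbb Ee_x\le\epsilon$.

Call $x$ *good, with sign* $\pm$, if both $s_x$ and $\varphi$ on the closed block are within $\varphi_0/2$ of $\pm\varphi_0$. Otherwise call $x$ *bad*. Since $\varphi$ is Lipschitz, bad blocks have $e_x\ge c_0>0$. Also $\operatorname{dist}(s_x,\{\pm\varphi_0\})^2\le Ce_x$.

For fixed $h\ne0$, the quantity $S^*-|\mathbb T|\min U_\theta$ controls the squared distance from the unique minimizer. So $\mathbb Es_x$ has the sign of $h$ once $\varepsilon$ and $1/N$ are small. By continuity there is a small $h^*$ with $\mathbb Es_x=0$. From now on $h=h^*$. Each sign then has probability at least $\frac12-\epsilon$.

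*Contours.* Surround each bad block by the concentric closed cube of side $4R+1$. Contours are the connected components of the union of these cubes. Let $k$ be a power of two, at most a tenth of the side of $\mathbb T$. A contour is *small* if its diameter is less than $k$. Its *hull* is obtained by filling its holes.

Let $\mathcal D$ be the set of bad blocks in the contours that are not small. Let $q_k$ be the probability that a given block lies in the hull of a small contour.

The boundary of a hull is connected, because $d\ge2$, so $\varphi$ has constant sign on it. Label each maximal hull with this sign, and each remaining good block with its own sign. This splits $\mathbb T\setminus\mathcal D$ into two sets $\Omega_\pm$ that do not touch. All their blocks within distance $2R$ of $\mathcal D$ are good, with sign equal to the label. Write $\mathcal G=(\mathcal D,\Omega_+,\Omega_-)$.

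**Lemma 7.1.** *If $q_k\le\epsilon$, then $\mathbb E|\mathcal D|\le\frac CN\big(1+|\mathbb T|e^{-c_RNk}\big)$.*

**Proof.** We have $v_\pm:=\mathbb P(x\in\Omega_\pm)\ge\frac14$ and $\mathbb E[|s_x\mp\varphi_0|;\,x\in\Omega_\pm]\le\epsilon$. Let $\Omega^\circ_\pm$ consist of the blocks of $\Omega_\pm$ at distance more than $2R$ from $\mathcal D$. Put

$$\mathcal F_\pm=\operatorname{Ent}(s_{\Omega^\circ_\pm}\mid\mathcal G)-N\,\mathbb E\sum_{x\in\Omega_\pm}(e_x+r_x).$$

We claim that

$$\mathcal F_\pm\le v_\pm\log Z+\tfrac18c_0N\,\mathbb E|\mathcal D|.\tag{7.1}$$

We treat the plus sign. Let $\mathcal F^*\le\log Z$ be the supremum of $\mathcal F(\sigma)$ over translation invariant $\sigma$ with $\mathbb E|\sigma_x-\varphi_0|\le\delta_1$. Take such a $\sigma$, independent of $s$. For a small constant $\kappa$, independent of $R$, put

$$\zeta(r)=\min\Big(1,\frac{1-e^{-\kappa\operatorname{dist}(r,\mathcal D)}}{1-e^{-\kappa R}}\Big).$$

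Define $\sigma'=\sigma$ outside $\Omega_+$, and $\sigma'_x=\varphi_0+\zeta(x)(s_x-\varphi_0)$ on $\Omega_+$. On $\Omega_+\setminus\Omega_+^\circ$ add independent uniform noise of size $1/N$. Then

$$\mathbb E|\sigma'_x-\varphi_0|\le\epsilon+(1-v_+)\delta_1\le\delta_1,$$

so $\mathcal F(\sigma')\le\mathcal F^*$.

To bound the energy of $\sigma'$ we use a trial function in (3.1). On $\Omega_+$ take $\varphi_0+\zeta(\varphi(s)-\varphi_0)$. Elsewhere take $\varphi_0+\min(1,\operatorname{dist}(\cdot,\Omega_+))(\varphi(\sigma)-\varphi_0)$.

On a good block with sign $+$, the energy $e_x$ is comparable to $\|\varphi-\varphi_0\|^2_{H^1(x)}+(s_x-\varphi_0)^2$. Scaling both deviations by the constant $\zeta(x)$ lowers it by at least $c(1-\zeta(x))e_x$. The variation of $\zeta$ over the block raises it by at most $C\kappa(1-\zeta(x)+2e^{-\kappa R})e_x$. For small $\kappa$ the net increase is at most $Ce^{-\kappa R}$.

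Each block of $\mathcal D$ costs at most $C\delta_1$ in expectation. The noise and the changes in the $r_x$ cost at most $\epsilon|\mathcal D|$.

For the entropy, condition on $\mathcal G$. The noisy spins cost $C\log N$ each. Apply the chain rule in a fixed order and use that conditioning lowers entropy. This gives Shearer's inequality

$$\operatorname{Ent}(\sigma_{\Omega_+^c}\mid\mathcal G)\ge(1-v_+)\operatorname{Ent}(\sigma).$$

Altogether,

$$\mathcal F^*\ge\mathcal F(\sigma')\ge\mathcal F_++(1-v_+)\mathcal F(\sigma)-\big(C\delta_1+CR^de^{-\kappa R}+\epsilon\big)N\,\mathbb E|\mathcal D|.$$

Taking the supremum over $\sigma$ proves (7.1).

Let $\mathsf H(\mathcal G)$ be the Shannon entropy of $\mathcal G$. By subadditivity of entropy,

$$\log Z\le\mathsf H(\mathcal G)+\mathcal F_++\mathcal F_--(c_0-\epsilon)N\,\mathbb E|\mathcal D|.$$

Use (7.1), the identity $1-v_+-v_-=\mathbb E|\mathcal D|/|\mathbb T|$, and $\log Z\ge-\epsilon N|\mathbb T|$. We get

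$$\tfrac12c_0N\,\mathbb E|\mathcal D|\le\mathsf H(\mathcal G).$$

A contour that is not small has $n\ge\max(1,k/C_R)$ bad blocks. There are at most $|\mathbb T|C_R^n$ choices for these blocks and the adjacent labels. By the Gibbs inequality,

$$\mathsf H(\mathcal G)-\tfrac14c_0N\,\mathbb E|\mathcal D|\le\log\sum_{\mathcal G}e^{-c_0N|\mathcal D|/4}\le\log2+|\mathbb T|e^{-c_RNk}.$$

The last two displays prove the lemma. ∎

We have $q_1=0$ and $q_{2k}\le q_k+Ck^d\,\mathbb E|\mathcal D|/|\mathbb T|$. By induction and Lemma 7.1, $q_k\le C/N$ for every allowed $k$.

For the largest $k$, the lemma gives $\mathbb P(\mathcal D\ne\emptyset)\le C/N$. If $\mathcal D$ is empty, a single label covers the torus. By Markov's inequality, each of the two events $\sum_x|s_x\mp\varphi_0|\le\epsilon|\mathbb T|$ has probability at least $\frac14$.

On these events, for $h$ near $h^*$, the quantity $-\partial_h(S^*+E)=\int\varphi-\partial_hE$ is within $\delta|\mathbb T|$ of $\pm\varphi_0|\mathbb T|$. Restricting the partition function to the appropriate event gives (c). ∎

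## 8. Proof of Theorem 3.1

Start from Theorem 3.4, with $\varepsilon_1$ small, and iterate Theorem 3.3. Let the torus grow along a subsequence on which, at every level $j$, the numbers $\alpha_i$ converge and the functions $\mathsf f_j$ converge in $C^2$. Let $\mathcal U$ be the set where $\theta_1\in\operatorname{int}(\Theta/4)$. By (3.6), it does not depend on $\gamma$, and it shrinks to $(\beta_0,\lambda_0)$ as $L_0\to\infty$.

*The flow.* If $d\ge5$, then $N_j$ grows and $\varepsilon_j$ decays geometrically. If $d=4$, induction gives

$$\varepsilon_j\le2^{1-j}\varepsilon_1+\frac C{N_j},\qquad\frac{N_{j+1}}{N_j}=1+\frac{3b_0}{N_j}+O(2^{-j}\varepsilon_1+N_j^{-5/4}).$$

So $N_j\ge N_1/2$ and $N_j\sim3b_0j$. In both cases the iteration never stops, and $\bar\varepsilon_j=\sup_{i\ge j}\varepsilon_i$ is small and tends to zero.

Let $T_j=-\partial t_j/\partial\beta$ and $H_j=\partial h_j/\partial\lambda$. Let $W_j$ be $N_j$ divided by the physical volume of a block of level $j$. By (3.4), at each step these three numbers are multiplied by

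$$\frac{L^2}{1+\alpha_1},\qquad\frac{L^3}{1+\alpha_3},\qquad\frac{L^{-4}}{1+\alpha_0}.$$

Put $A_j=T_j/(W_jH_j^2)$ and $B_j=g/(W_j^3H_j^4)$. If $d\ge5$, both converge to positive limits. If $d=4$, by (3.5) their successive ratios are $1-b_0/N_j$ and $1-3b_0/N_j$, up to summable errors. So $j^{1/3}A_j$ and $jB_j$ converge to positive limits. In all cases $T_j^3\asymp H_j^2$.

*The critical point.* The parallelograms $\{\theta_j\in\Theta\}$ are nested and shrink to a point $(\beta_c,\lambda_c)$. At that point $\theta_j=O(\bar\varepsilon_j)$. By (3.4), the slope of the level lines of $h_j$ changes by $O(\varepsilon_jT_j/H_j)$ at each step, so it converges to some $k_c$. On the $j$-th parallelogram,

$$\theta_j=\hat\theta_j+O(\bar\varepsilon_j),\qquad\hat\theta_j:=(-T_j\tau,\,H_j\bar h).\tag{8.1}$$

*The regular part.* On the same parallelogram,

$$p=p_j^{\rm reg}+W_j\,\hat p_j(\theta_j).\tag{8.2}$$

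Here $\hat p_j$ is the limit of $\hat p$ at level $j$, and the $C^2$ function $p^{\rm reg}_j$ collects the $\mathsf f_i$ with $i<j$.

In the coordinates $(\tau,\bar h)$, the term of level $i\ge1$ contributes $O(\varepsilon_iW_iH_i)$ to $\partial_{\bar h}$. It contributes $O(\varepsilon_iW_iH_i^2)$ to $\partial^2_{\bar h}$ and $O(\varepsilon_iW_iH_iT_i)$ to $\partial_\tau\partial_{\bar h}$. The sequence $W_iH_i$ decays geometrically, while $W_iH_i^2$ and $W_iH_iT_i$ grow geometrically. Hence $\partial_\lambda p_j^{\rm reg}(\beta_c,\lambda_c)$ has a limit $\rho_c$. Uniformly on the $j$-th parallelogram,

$$\partial_\lambda p_j^{\rm reg}=\rho_c+o(W_jH_j),\qquad\partial_\lambda^2p_j^{\rm reg}=o(W_jH_j^2).\tag{8.3}$$

*The stopping scale.* For a non-critical point of $\mathcal U$, let $j$ be the last index with $\hat\theta_j\in\Theta/2$. Then $|\hat\theta_j|_\infty\ge\vartheta/(4L^3)$ and $1/H_j\asymp|\tau|^{3/2}+|\bar h|$. In $d=4$, moreover, $\mathcal L\sim2j\log L$. So there are $A,B>0$ such that, in all dimensions $d\ge 4$,

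$$A_j\sim A\mathcal L^{-1/3},\qquad B_j\sim B\mathcal L^{-1}.\tag{8.4}$$

Put $\phi^\pm=(\rho^\pm-\rho_c)/(W_jH_j)$. Consider a sequence of points tending to the critical point, along which $\hat\theta_j\to\theta^*$. By (8.2), (8.3) and Theorem 3.5(a), the convex functions $h_j\mapsto(p-\rho_c\bar h)/W_j$ converge, up to additive constants, to $-\min U_{(t^*,h_j)}$. Convexity then implies that

$$\text{all limit points of }\phi^\pm\text{ lie in the convex hull of the minimizers of }U_{\theta^*}.\tag{8.5}$$

*Proof of (i).* Away from the critical point, apply (8.1), (8.2) and Theorem 3.5(b). The bound on third derivatives shows that $p$ is $C^2$ near every such point with $\tau\le0$. At the critical point, (8.5) and monotonicity in $\lambda$ give $\rho^\pm=\rho_c$.

*Proof of (ii).* For $\tau>0$, take the stopping scale of the point $(\tau,0)$. Apply Theorem 3.5(c) and pass to a subsequence of tori along which $h^*$ converges. This gives a point $\lambda(\beta)$ in $\mathcal U$ with

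$$|h_j|\le\delta,\qquad\phi^+-\phi^-\ge2(\varphi_0-\delta)>0.$$

As $\tau\to0$ we may let $\delta\to0$. Then $\bar h=o(\tau^{3/2})$, and (8.5) gives $\phi^\pm=\pm\varphi_0+o(1)$. Since $W_jH_j\varphi_0\sim(A_j\tau/B_j)^{1/2}$, the stated formula follows from (8.4).

By (8.5), the rescaled density increases by only $2\varphi_0+o(1)$ across a window $|h_j|=o(1)$. So the window contains only one jump of this size. Jumps of $\partial_\lambda p$ are upper semicontinuous in $(\beta,\lambda)$. Hence $\lambda(\beta)$ is continuous for small $\tau$.

*Proof of (iii).* If $U_{\theta^*}$ has one minimizer, (8.5) identifies the limit of $\phi^\pm$. If it has two, monotonicity and (ii) exclude all values strictly between them. In either case

$$H_j\bar h=-T_j\tau\,\phi^\pm+g(\phi^\pm)^3+o(1).$$

Divide by $H_j$ and use (8.4).

*Proof of (iv).* Theorem 3.5(b) and (8.3) give, with $\phi=\phi^\pm$,

$$\frac{\partial\rho}{\partial\lambda}=(1+o(1))\frac{W_jH_j^2}{-T_j\tau+3g\phi^2}=\frac{1+o(1)}{A_j|\tau|+3B_jm^2}.$$

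This completes the proof of Theorem 3.1, and Theorem 1.1 is a special case. ∎

# Appendix. Proof of Proposition 4.3

We use the dynamical form of the Helffer–Sjöstrand representation [11]. Substitute $\sigma=\chi(\psi)$ and add $\Lambda^{-1}\sum_xv(\psi_x)$ to $G$. For a strong wall, (4.6) then holds for all real $\psi$.

Let $X=X(y)$ be the stationary solution of

$$dX=-\nabla G(X,y)\,du+\sqrt{2/N}\,dW,$$

with the same Brownian motion for all $y$. Then $\partial_yF[G]=\mathbb E\,\partial_yG(X,y)$.

*Basic estimates.* Conjugate the Hessian by $e^{-\omega_2|x-x_0|}$. By (4.6), this changes its symmetric part by at most $C_1\omega_2^2/\Lambda$. For small $\omega_2$, the propagator of the linearized equation over a time $u$ therefore satisfies

$$|\Pi(x,x')|\le e^{-c_1u/(2\Lambda)-\omega_2|x-x'|}.\tag{A.1}$$

This holds for every realization of the noise.

The same weighted convexity has two more consequences. Itô's formula, applied to $\sum_xe^{-2\omega_2|x-x_0|}(X_x-\sigma^0_x)^2$ and to its square, gives

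$$\mathbb E|X_x-\sigma_x^0|^4\le\mathsf A^CN^{-2}.\tag{A.2}$$

If $X^v$ is the solution for $G+vE$, $0\le v\le1$, then

$$|X^v_x-X_x|\le\mathsf A^C\|E\|_1.\tag{A.3}$$

*Trees.* Differentiate the equation in $y$ repeatedly and use Duhamel's formula. An $n$-th derivative of $F$ becomes the expectation of a finite sum over trees. The vertices carry derivatives of $G$ of order at most $n$. The inner edges carry propagators, integrated in time. By (A.1), $\|F\|_n\le\mathsf A^{C_n}$ at rate $\omega_2/2$ whenever $\|G\|_n\le\mathsf A$. The same trees with $X\equiv\sigma^0$ give the derivatives of $\sigma^0$ and of $G(\sigma^0,y)$.

We also use the interpolation inequality

$$\|\phi\|_{C^k}\le C\|\phi\|_\infty^{1-k/n}\|\phi\|_{C^n}^{k/n},\tag{A.4}$$

applied in boundedly many variables at a time. We take $\omega_0=\omega_2/50$.

*Proof of (i).* For $k\ge3$, a $k$-th $s$-derivative of $F$ is a constant times $N^{k-1}$ times a cumulant of the bounded variables $(P\sigma)_B$. Three $\theta$-derivatives of their moments are controlled by the trees. So these derivatives are at most $(\mathsf AN)^{C_k}$, for every $k$.

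Given a derivative of order seven, choose two sites $B,B'$ that realize its diameter. Apply (A.4) to $\partial_B\partial_{B'}\partial_\theta^lF$, which is at most $\mathsf A^Ce^{-\omega_2|B-B'|/2}$. This proves (i).

*Proof of (ii).* Let $Y=X-\sigma^0$ and let $\mathsf Q$ be the Hessian at $\sigma^0$. Integration by parts gives $\mathbb E\,\partial_xG(X)=0$ and $\mathbb E\,Y_x\partial_{x'}G(X)=\delta_{xx'}/N$. Expand these identities and use (A.2). Up to errors $\mathsf A^CN^{-3/2}$,

$$\mathbb E\,Y\otimes Y=\frac{\mathsf Q^{-1}}N,\qquad\mathbb EY=-\frac1{2N}\mathsf Q^{-1}\partial_\sigma^3G(\mathsf Q^{-1},\cdot).$$

Substitute in $\mathbb E\,\partial_yG(X,y)$. The first derivatives of $F-G(\sigma^0,y)-\Omega/N$ are then at most $\mathsf A^CN^{-3/2}$, per unit volume in the case of $\theta$.

By (A.1) and the trees, the higher derivatives of $F$, of $G(\sigma^0,y)$ and of $\Omega$ are at most $\mathsf A^Ce^{-\omega_2\operatorname{diam}/2}$. By (A.4), the derivatives of the difference up to order six are at most $\mathsf A^CN^{-1.45}$. The geometric mean of these two bounds, with exponents $\frac1{10}$ and $\frac9{10}$ respectively, proves (ii).

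*Proof of (iii).* We have $F_E=\int_0^1\mathbb E\,E(X^v,y)\,dv$. Differentiate at most five times, and compare with the trees for $E(\sigma^0,y)$, one factor at a time. Every factor has a deterministic bound.

By (A.2) and (A.3), the vertex carrying the observable $E$ changes in expectation by at most $\mathsf A^C\bar\varepsilon(\bar\varepsilon+N^{-1/2})$. This uses six derivatives of $E$. Every other vertex changes by at most $\mathsf A^C(\bar\varepsilon+N^{-1/2})$. By Duhamel's formula, so does every propagator. This proves the first assertion.

For the sixth derivative, compare the trees of $F[G+E]$ and $F[G]$ directly. By (A.3), the terms without a sixth derivative of $E$ differ by at most $\mathsf A^C\|E\|_5$.

In the remaining terms, each of the six legs of that vertex leads to a single $y$-index. Replace the factors along these legs by their values at $\sigma^0$. This costs at most $\mathsf A^C\bar\varepsilon(\|E\|_5+N^{-1/2})$. By stationarity, the expectation of the vertex does not depend on time. The time integrals then produce six copies of the derivative of $y\mapsto(\sigma^0,y)$, as asserted. ∎
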